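\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\OP}{O_{\mathbb P}(1)}
\newcommand{\rr}{\mathsf r}
\newcommand{\bb}{\mathsf b}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness and local limits for the random Euclidean assignment problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider two independent Poisson point processes of equal intensity in $\R^d$, $d\ge3$, and charge the $\gamma$-th power of the distance for matching a point of one with a point of the other. For every $\gamma>0$ we prove that there is exactly one stationary matching of minimal cost, that it is a deterministic function of the points, and that every almost optimal matching shares most of its edges. For the total edge length and for concave powers this identifies the local limit of the optimal assignment between two samples in a convex window, and it yields asymptotic essential uniqueness and laws of large numbers for edge-length functionals. For these costs we also classify the stationary matchings of finite cost that no finite rearrangement improves.
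\end{abstract}

\section{Introduction and results}

The limit theory of a random spatial graph usually rests on a stationary graph that describes it near a typical point. Schulte and Th\"ale \cite{ST} obtain the asymptotic mean and variance of the edge-length functionals of the radial spanning tree from the directed spanning forest, and the minimal spanning forest does the same service for the minimal spanning tree \cite{AS}. In both cases an edge can be recognised by exploring the points around it. No such exploration is available for graphs that solve a global optimisation problem. A good deal is known about the optimal \emph{value} of such problems, including, by recent work of Su \cite{Su}, central limit theorems for planar tours and one-colour matchings. Much less is known about the \emph{optimiser}.

We consider the assignment problem, in which $n$ red points are matched with $n$ blue points at least total cost. For uniform points its value has been studied since \cite{AKT}, and limiting constants for $d\ge3$ were obtained in \cite{DY,BB,GT}. For independent edge costs, Aldous \cite{Al} identified the local limit of the optimal assignment and proved its \emph{asymptotic essential uniqueness}: an almost optimal solution has almost the same edges. He raised the same question for Euclidean problems, with the travelling salesman problem as his example. In infinite volume, Huesmann and Sturm \cite{HS} showed that the optimal coupling of Lebesgue measure with a Poisson process is unique, using that one marginal is absolutely continuous. Holroyd, Janson and W\"astlund \cite{HJW} settled the uniqueness of minimal matchings of two Poisson processes on the line, proved existence results in higher dimensions, and left uniqueness there open. To our knowledge neither uniqueness nor the existence of a local limit was known for the problems below.

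Let $R$ and $B$ be independent Poisson point processes of intensity one in $\R^d$, called red and blue. A \emph{stationary matching} is a random perfect matching $M$ of $R$ with $B$, possibly using extra randomness, such that the law of $(R,B,M)$ is translation invariant. It is a \emph{factor} if it is a translation equivariant function of $(R,B)$. We write $M(x)$ for the partner of $x$, and define the typical edge $Z_M$ and the cost of $M$ by
$$
\E g(Z_M)=\E\sum_{r\in R\cap[0,1]^d}g(M(r)-r),\qquad \cC(M)=\E c(Z_M).
$$
Here $c(z)=\|z\|^\gamma-\langle\theta,z\rangle$, and throughout we assume one of the following:
\begin{equation}\label{eq:range}
\begin{gathered}
d\ge3,\ \gamma>0,\ \theta=0;\qquad\quad d=2,\ 0<\gamma<1,\ \theta=0;\\
d\ge3,\ \gamma=1,\ \|\theta\|<1.
\end{gathered}
\end{equation}
The linear term is only needed for Theorem \ref{thm:min}. Let $\beta$ be the infimum of $\cC(M)$ over all stationary matchings. By \cite{HPPS} there is a stationary matching whose typical edge has all moments if $d\ge3$, and all moments of order less than one if $d=2$, while in the plane the first moment is always infinite. So $\beta<\infty$, and for $\theta=0$ the range \eqref{eq:range} contains every case with $d\ge2$ in which this is so.

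\begin{theorem}\label{thm:unique}
There is a factor matching $M_*$ with $\cC(M_*)=\beta$. For every $\delta>0$ there is an $\varepsilon>0$ such that each stationary matching $M$ with $\cC(M)\le\beta+\varepsilon$ satisfies
$$
\E\sum_{r\in R\cap[0,1]^d}\I\{M(r)\ne M_*(r)\}\le\delta .
$$
In particular, every stationary matching of cost $\beta$ equals $M_*$ almost surely.
\end{theorem}

For $\gamma=2$ this gives a unique optimal quadratic transport between two independent Poisson processes. For $\theta=0$, uniqueness implies that $M_*$ commutes with all isometries.

We turn to finite samples. Let $W\subset\R^d$ be a convex body of volume one containing the origin, and let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform in $W_n=n^{1/d}W$. The cost of a permutation $\pi$ is $\sum_i\|X_i-Y_{\pi(i)}\|^\gamma$. Let $\pi_n$ be optimal and let $F_n$ be its cost.

\begin{theorem}\label{thm:finite}
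Let $\theta=0$ and $\gamma\le1$.
\begin{itemize}
\item[(a)] We have $\E F_n/n\to\beta$, and the samples can be coupled with $(R,B)$ so that the expected number of edges of $\pi_n$ that are not edges of $M_*$ is $o(n)$.
\item[(b)] With the maximum taken over all $\pi$ of cost at most $F_n+\varepsilon n$,
$$
\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\frac1n\,\E\max_\pi|\{i:\pi(i)\ne\pi_n(i)\}|=0 .
$$
\item[(c)] If $g$ is measurable and $|g(z)|/(1+\|z\|^\gamma)$ is bounded, then
$$
\frac1n\sum_{i=1}^ng(Y_{\pi_n(i)}-X_i)\longrightarrow\E g(Z_{M_*})\qquad\text{in }L^1 .
$$
\end{itemize}
\end{theorem}

Part (b) is asymptotic essential uniqueness. Part (c) shows that the empirical distribution of the edges converges. With $g(z)=\|z\|^a$, $0\le a\le\gamma$, it gives a law of large numbers for the analogues of the edge-length functionals of \cite{ST}.

Following \cite{HJW}, call a perfect matching \emph{minimal} if the sum of the $\gamma$-th powers of the edge lengths cannot be lowered by rematching finitely many points. For $\gamma=1$ let $M_\theta$ denote the matching $M_*$ belonging to $\theta$.

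\begin{theorem}\label{thm:min}
The matching $M_*$ is minimal in all cases \eqref{eq:range}.
\begin{itemize}
\item[(a)] If $\gamma<1$, it is the only stationary minimal matching of finite cost.
\item[(b)] If $\gamma=1$, the ergodic stationary minimal matchings with $\E\|Z_M\|<\infty$ are exactly the factors $M_\theta$, $\|\theta\|<1$. Uncountably many of these are distinct.
\end{itemize}
\end{theorem}

Our results come without rates, and the method does not cover one-colour matchings. For $\gamma>1$ the finite problem that we control is the one in which points may also be matched to the boundary (Proposition \ref{prop:main}). We do not prove Theorem \ref{thm:finite} for these exponents.

The idea behind Theorem \ref{thm:unique} is the following. Two almost optimal matchings can differ at a positive fraction of the points only along very long alternating paths. On such a path the alternating sum of the costs is essentially an increment of the dual potential. But most red points on the path can be moved a little without changing either matching, and these moves make the alternating sum diffuse. The two facts are compatible as long as the potential follows the moves. The main new step is to approximate the potential, up to an error of order one, by the cost per point of inserting $m$ points at one place. For large $m$ this quantity hardly reacts to a single move, and an integration by parts along the path produces a contradiction.

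Krishnan and Ray \cite{KR} excluded infinite disagreement paths by local perturbations in the disordered monomer--dimer model, where vertices may stay unmatched. The conflict between a bounded energy difference and accumulating fluctuations goes back to Imry and Ma and to Aizenman and Wehr \cite{AW}. Our moves use a form of the isolation lemma \cite{MVV}, and the integration by parts is the identity behind Stein's exchangeable pairs.

Section \ref{sec:prel} collects background material. The three theorems are proved in Sections \ref{sec:unique}, \ref{sec:finite} and \ref{sec:min}.

\section{Preliminaries}\label{sec:prel}

\paragraph{Notation.} We put $c(x,y)=c(y-x)$, where $x$ is the red end of the edge. By \eqref{eq:range} this is comparable with $\|x-y\|^\gamma$. The letter $C$ stands for constants depending only on $d,\gamma,\theta$ and $W$. For $L\in\mathbb N$ let $Q=[0,L]^d$ and $V=L^d$, and let $\eta=(R_Q,B_Q)$ be the restriction of $(R,B)$ to $Q$.

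\paragraph{Poisson point processes.} We write $\eta+x^\rr$ and $\eta+x^\bb$ for $\eta$ with a red or a blue point added at $x$. We put $D_x^\rr G(\eta)=G(\eta+x^\rr)-G(\eta)$ and define $D_x^\bb G$ likewise. The Mecke formula states that, for $G\ge0$,
\begin{equation}\label{eq:mecke}
\E\sum_{r\in R_Q}G(r,\eta)=\int_Q\E G(x,\eta+x^\rr)\,\dd x ,
\end{equation}
and the same holds for blue points. If $\eta_t$ has intensity $t$ in each colour and $G$ grows at most linearly in the number of points, then
\begin{equation}\label{eq:russo}
\frac{\dd}{\dd t}\E G(\eta_t)=\int_Q\E\big[D_x^\rr G(\eta_t)+D_x^\bb G(\eta_t)\big]\,\dd x ,
\end{equation}
see \cite[Chapters 4 and 19]{LP}.

\paragraph{The problem in a cube.} We use a boundary version of the assignment problem, as in \cite{BB}. A \emph{plan} $N$ matches some red points of $\eta$ with blue points and joins all other points to a symbol $\partial$. An edge from $x$ to $\partial$ has length $\operatorname{dist}(x,\partial Q)$, and we put
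$$
c(r,\partial)=\min_{p\in\partial Q}c(r,p),\qquad c(\partial,b)=\min_{p\in\partial Q}c(p,b),\qquad c(\partial,\partial)=0 .
$$
Let $c(N)$ be the total cost of $N$, let $F=F(\eta)$ be its minimum, and let $A=A(\eta)$ be the minimiser. Moving an endpoint of an edge of length $t$ by at most $\sqrt d$ changes its cost by at most
\begin{equation}\label{eq:lip}
C(1+t)^{\max\{\gamma-1,0\}} .
\end{equation}

For distinct $b,b'\in B_Q\cup\{\partial\}$ the function $x\mapsto c(x,b')-c(x,b)$ is piecewise real analytic and nowhere locally constant, since $d\ge2$. Its level sets are therefore null. Two distinct plans differ at some red point, so the difference of their costs almost surely avoids any given countable set. Hence $A$ is almost surely unique, and so is the penalised minimiser $A_\lambda$ used below.

By linear programming duality for bipartite matchings there is a function $y$ on the points of $\eta$, extended by $y(\partial)=0$, such that $\sum_xy(x)=F$ and all \emph{slacks}
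$$
s(r,b)=c(r,b)-y(r)-y(b),\qquad r\in R_Q\cup\{\partial\},\ b\in B_Q\cup\{\partial\},
$$
are non-negative. We take the $y$ of least Euclidean norm. If $N$ is a plan for a subset $\eta'$ of $\eta$ and $s(N)$ is the sum of its slacks, then
\begin{equation}\label{eq:dual}
c(N)=\sum_{x\in\eta'}y(x)+s(N).
\end{equation}
In particular, the edges of $A$ have slack zero.

\paragraph{Stationary limits.} Let $M$ be a stationary matching of finite cost. The expected number of its edges with exactly one endpoint in $Q$ is at most
\begin{equation}\label{eq:cross}
CV\,\E\min\{1,\|Z_M\|/L\},
\end{equation}
and by dominated convergence their expected total cost is $o(V)$. The same holds for $W_n$, with $V=n$ and $L=n^{1/d}$. Redirecting these edges to $\partial$ gives a plan $N_M$ with
\begin{equation}\label{eq:restrict}
\E c(N_M)\le\cC(M)V+o(V).
\end{equation}
The next lemma goes in the opposite direction.

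\begin{lemma}\label{lem:compact}
Let $\Lambda_k$ be dilates of a convex body with $\vol\Lambda_k\to\infty$. Let $N_k$ be random partial matchings of $R$ and $B$ in $\Lambda_k$ that leave $o(\vol\Lambda_k)$ points unmatched in expectation and have expected cost at most $(\alpha+o(1))\vol\Lambda_k$. Seen from a uniform point of $\Lambda_k$, the triples $(R,B,N_k)$ have subsequential limits in law, and each limit is a stationary matching of cost at most $\alpha$.
\end{lemma}

\begin{proof}
Mark each point $x$ with $N_k(x)-x$, or with $\infty$ if it is unmatched. The mark space $\R^d\cup\{\infty\}$ is compact, so subsequential limits exist. They are stationary because the uniform distributions on $\Lambda_k$ are asymptotically invariant. The expected fraction of points whose mark has norm above $K$ is at most $C\alpha K^{-\gamma}+o(1)$. Hence in the limit all marks are finite and describe a perfect matching. The bound on its cost is Fatou's lemma.
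\end{proof}

By \eqref{eq:restrict}, $\limsup\E F/V\le\beta$. A plan of expected cost $O(V)$ joins only $o(V)$ points to $\partial$ in expectation, because all but $o(V)$ points are at distance more than $\sqrt L$ from $\partial Q$. Applying Lemma \ref{lem:compact} to $A$, we conclude that
\begin{equation}\label{eq:limit}
\E F/V\to\beta,\qquad\text{and some stationary matching has cost }\beta .
\end{equation}

\paragraph{Tightness.} Tile $Q$ by $V$ unit cubes and write $U_x$ for the one containing $x$. Let $U$ be one of these cubes, chosen uniformly and independently. A quantity depending on $(U,\eta)$, and possibly on independent auxiliary points, is called $\OP$ if its laws are tight as $L$ varies. We use two consequences of the Cauchy--Schwarz inequality.
\begin{itemize}
\item[(T1)] An $\OP$ quantity remains so if $\eta$ is replaced by $\eta+x^\rr$ or $\eta+x^\bb$, with $x$ uniform in $U$. Indeed, by \eqref{eq:mecke} the new law has as density the number of points of that colour in $U$.
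\item[(T2)] If $G_U=\OP$, then the expected number of points of $\eta$ in cubes with $|G_U|>K$, divided by $V$, tends to zero as $K\to\infty$, uniformly in $L$.
\end{itemize}
Let $E_U(\eta)$ be the greatest length of an edge of $A(\eta)$ with an endpoint in $U$. Summed over all cubes, $E_U^\gamma$ is at most $CF$, so $E_U=\OP$.

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

We begin with three lemmas on the dual potential. The potential need not be tight, and neither need the cost of adding one point. The first lemma shows that the costs for the two colours cancel.

\begin{lemma}\label{lem:gap}
Let $S(x,\eta)=D_x^\rr F(\eta)+D_x^\bb F(\eta)$. Then $\E\int_Q|S(x,\eta)|\,\dd x\le CV$.
\end{lemma}

\begin{proof}
For $t>1$, obtain $\eta_1$ from $\eta_t$ by keeping each point with probability $1/t$. Applying \eqref{eq:dual} with the potential of $\eta_t$ gives $\E F(\eta_1)\ge\E F(\eta_t)/t$. Hence, by \eqref{eq:russo},
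$$
\E\int_QS(x,\eta)\,\dd x\le\E F\le CV .
$$
It remains to bound the negative part. Let $r$ be the partner of $x$ in $A(\eta+x^\bb)$ and let $b$ be its partner in $A(\eta+x^\rr)$. Call the lengths of these edges $e$ and $e'$. Deleting the edge at $x$ and using \eqref{eq:dual}, we find
\begin{equation}\label{eq:addone}
D_x^\bb F\ge-y(r),\qquad D_x^\rr F\ge-y(b).
\end{equation}
Thus $S\ge-c(r,b)\ge-C(e^\gamma+e'^\gamma)$. By \eqref{eq:mecke}, the expected integral of $e^\gamma+e'^\gamma$ over $x\in Q$ is at most $C\,\E F$.
\end{proof}

Fix $m\in\mathbb N$. For each unit cube $U$ let $\zeta_U$ consist of $m$ independent uniform blue points in $U$, independent of everything else, and put
$$
\Phi_U=\frac{F(\eta+\zeta_U)-F(\eta)}m .
$$
Let $N_U$ be the set of edges of $A(\eta+\zeta_U)$ that do not meet $\zeta_U$. Slacks always refer to the potential $y$ of $\eta$. We define
$$
T_U=m+s(N_U)+\max_{b\in B\cap U}|\Phi_U-y(b)|
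$$
if $U$ contains a point of $B$, and $T_U=0$ otherwise.

\begin{lemma}\label{lem:potential}
For each fixed $m$ we have $T_U=\OP$.
\end{lemma}

\begin{proof}
Let $b_0\in B\cap U$. All error terms below are uniform in $b_0$. Write $x_1,\dots,x_m$ for the points of $\zeta_U$, let $\eta^j$ be $\eta$ with the first $j$ of them added, and put $I_j=F(\eta^j)-F(\eta^{j-1})$. By Lemma \ref{lem:gap} and (T1), $S(x_{j+1},\eta^j)=\OP$ for each $j<m$.

Let $r_0=A(b_0)$ and let $b$ be the partner of $x_1$ in $A(\eta+x_1^\rr)$. Since $y(r_0)+y(b_0)\ge0$, we have $y(b)\le c(r_0,b)+y(b_0)$. Moreover,
$$
c(r_0,b)\le C\big(1+E_U(\eta)+E_U(\eta+x_1^\rr)\big)^\gamma=\OP .
$$
So \eqref{eq:addone} yields
$$
I_1=S(x_1,\eta)-D^\rr_{x_1}F(\eta)\le y(b_0)+\OP .
$$

Next let $1\le j<m$ and $\omega=\eta^j+x_{j+1}^\rr$. Remove the blue point $x_j$ and the red point $x_{j+1}$ from $A(\omega)$, and join their partners unless they were matched with each other. This gives a plan for $\eta^{j-1}$, whence
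$$
F(\eta^{j-1})\le F(\omega)+C(1+E_U(\omega))^\gamma .
$$
By (T1) this says that $D^\rr_{x_{j+1}}F(\eta^j)\ge-I_j-\OP$. Therefore
$$
I_{j+1}=S(x_{j+1},\eta^j)-D^\rr_{x_{j+1}}F(\eta^j)\le I_j+\OP .
$$
As $\Phi_U$ is the average of the $I_j$, we obtain $\Phi_U\le y(b_0)+\OP$.

Finally, let $r_1,\dots,r_m$ be the partners of $x_1,\dots,x_m$ in $A(\eta^m)$. Then $c(r_j,b_0)=\OP$, and \eqref{eq:dual} applied to $N_U$ gives
$$
m\Phi_U\ge s(N_U)-\sum_{j=1}^my(r_j)\ge s(N_U)+m\,y(b_0)-\sum_{j=1}^mc(r_j,b_0).
$$
Together with the upper bound on $\Phi_U$ this shows that $s(N_U)$ and $\Phi_U-y(b_0)$ are both $\OP$.
\end{proof}

For $\gamma>1$ the bound \eqref{eq:lip} is not uniform, and we must know that edges of small slack are short. In this case let $\rho(r)$ be the greatest length of an edge $(r,b)$ with $b\in B_Q\cup\{\partial\}$ and $s(r,b)\le1$. For $\gamma\le1$ put $\rho=0$.

\begin{lemma}\label{lem:long}
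We have $\max_{r\in R\cap U}\rho(r)=\OP$.
\end{lemma}

\begin{proof}
Let $\gamma>1$ and fix $\varepsilon\in(0,1)$ with $2(1/2+2\varepsilon)^\gamma<1$. Suppose that $(r,b)$ has length $t$ and slack at most one. Let $z$ be the midpoint of the segment from $r$ to $b$, or to the nearest boundary point if $b=\partial$. If an edge $(r',b')$ of $A$ has length at most $\varepsilon t$ and $\|r'-z\|\le\varepsilon t$, then
$$
t^\gamma-1\le y(r)+y(b)\le c(r,b')+c(r',b)-c(r',b')\le2(1/2+2\varepsilon)^\gamma t^\gamma .
$$
This is impossible for large $t$. So for large $t$, all red points within distance $\varepsilon t$ of $z$ have $A$-edges longer than $\varepsilon t$.

For each power of two $u\le\sqrt dL$, divide $Q$ into equal cubes with side between $\varepsilon u/(2\sqrt d)$ and $\varepsilon u/\sqrt d$. Call such a cube bad if all its red points have $A$-edges longer than $\varepsilon u$. If $u\le t<2u$, the cube containing $z$ is bad. A bad cube either contains less than half the mean number of red points, or its red points have edges of total cost at least $u^{d+\gamma}/C$. By Chebyshev's inequality and $\E F\le CV$, the expected number of bad cubes is at most $CVu^{-d}(u^{-d}+u^{-\gamma})$. Each of them is within distance $u$ of at most $Cu^d$ unit cubes. Summing over $u\ge K/2$, we see that for large $K$ the probability that the maximum exceeds $K$ is at most $C(K^{-d}+K^{-\gamma})$.
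\end{proof}

We now come to the central step. For $\lambda\in(0,1]$ let $A_\lambda$ be the plan that minimises
$$
c(N)+\lambda\,|\{r\in R_Q:N(r)=A(r)\}| ,
$$
and let $\cD_\lambda=\{r\in R_Q:A_\lambda(r)\ne A(r)\}$. Comparing an arbitrary plan $N$ with $A_\lambda$ shows that
\begin{equation}\label{eq:compare}
|\{r\in R_Q:N(r)\ne A(r)\}|\le|\cD_\lambda|+\frac{c(N)-F}\lambda .
\end{equation}

\begin{proposition}\label{prop:main}
We have $\lim\limits_{\lambda\downarrow0}\limsup\limits_{L\to\infty}V^{-1}\E|\cD_\lambda|=0$.
\end{proposition}

\begin{proof}
Comparing $A_\lambda$ with $A$ gives
\begin{equation}\label{eq:slack}
s(A_\lambda)=c(A_\lambda)-F\le\lambda|R_Q| ,
\end{equation}
so $\E c(A_\lambda)\le CV$. Suppose that the assertion is false. Then there is a $\delta>0$ such that, for arbitrarily small $\lambda$, we have $\E|\cD_\lambda|\ge\delta V$ for infinitely many $L$. We consider only such $\lambda$ and $L$. Constants $K,\tau,m,H,j_0,J$ will be chosen in this order, independently of $\lambda$ and $L$. After that we take $\lambda$ small and then $L$ large.

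\medskip\noindent\emph{Step 1: Moving one point.}
Let a red point $r$ vary in $U_r$, with all other points fixed. Call two positions equivalent if they give the same partner $A(r)$, the same partner $A_\lambda(r)$, and the same truth value of $\rho(r)\le K$. The class of $r$ is its \emph{cell}.

Apart from null sets, the entire plans $A$ and $A_\lambda$ stay the same while $r$ moves in its cell. Indeed, once $A(r)$ is given, the rest of $A$ solves a problem in which the position of $r$ does not appear. Once $A$ and $A_\lambda(r)$ are given, the same is true of the rest of $A_\lambda$.

Let $\tilde r$ be uniform in the cell of $r$. A tilde will mark quantities computed after moving $r$ to $\tilde r$, with the $\zeta_U$ unchanged. Since the cells partition $U_r$, formula \eqref{eq:mecke} gives the exchange identity
\begin{equation}\label{eq:exchange}
\E\sum_{r\in R_Q}G(r,\tilde r,\eta\setminus r)=\E\sum_{r\in R_Q}G(\tilde r,r,\eta\setminus r).
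\end{equation}

If both partners of $r$ are blue points, put
$$
f_r(x)=c(x,A_\lambda(r))-c(x,A(r)),\qquad f(r)=f_r(r).
$$
Let $v(r)$ be the variance of $f_r(\tilde r)$ given $\eta$. We call $r$ \emph{good} if its two partners are distinct blue points within distance $K$ of $U_r$, if $\rho(r)\le K$, and if $v(r)\ge\tau$. This is a property of the cell. We claim that $K$ and $\tau>0$ can be chosen so that, for large $L$,
\begin{equation}\label{eq:good}
\E|\{r:r\text{ is good}\}|\ge\delta V/2 .
\end{equation}
By the cost bounds, Lemma \ref{lem:long} and (T2), a large $K$ ensures that in expectation at most $\delta V/4$ points of $\cD_\lambda$ violate one of the first two conditions. To treat the third, let $q(b,b',\tau)$ be the supremum of the volumes of the subsets of $[0,1]^d$ on which $c(\cdot,b')-c(\cdot,b)$ has variance less than $\tau$. For $b\ne b'$ this function has null level sets, so Chebyshev's inequality gives $q(b,b',\tau)\to0$ as $\tau\to0$. By \eqref{eq:mecke}, the expected number of points violating only the third condition is at most $V\iint q(b,b',\tau)\,\dd b\,\dd b'$, where $b,b'$ range over the $K$-neighbourhood of $[0,1]^d$. By dominated convergence this is at most $\delta V/4$ for small $\tau$, which proves \eqref{eq:good}.

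For good $r$ the oscillation of $f_r$ on $U_r$ is at most a constant $w=w(K)$. We define
$$
\xi(r)=f(r)-\E[f_r(\tilde r)\mid\eta]
$$
for good $r$, and $\xi(r)=0$ otherwise. Then $|\xi|\le w$.

\medskip\noindent\emph{Step 2: Chains.}
Let $\ell\in\mathbb N$. A \emph{chain} is a sequence $\Gamma=(b_0,r_1,b_1,\dots,r_{2\ell},b_{2\ell})$ of blue and red points with distinct $r_i$ and
$$
b_{i-1}=A(r_i),\qquad b_i=A_\lambda(r_i).
$$
A chain is determined by any one of its entries together with the index of that entry. The set of chains is not affected by a move within a cell.

Assume that $\lambda\ell<\sqrt\tau$. Then, for each $i$, all but $o(V)$ good points, in expectation, occur as the entry $r_i$ of a chain. To see this, follow $A$ and $A_\lambda$ alternately from a good point $r$. The construction can fail in two ways. First, we may meet a point joined to $\partial$. There are $o(V)$ such points in expectation, and each affects at most $C\ell$ starting points. Second, $r$ may lie on an alternating cycle with fewer than $2\ell$ red points. Switching this cycle improves neither $A$ nor $A_\lambda$, so the sum of $f$ over it lies in $[0,2\lambda\ell]$. This remains true as $r$ moves in its cell. Hence $v(r)\le(\lambda\ell)^2<\tau$, which is impossible for good $r$.

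Put $\sigma_i=1$ for $i\le\ell$ and $\sigma_i=-1$ for $i>\ell$. Abbreviate $\Phi(b)=\Phi_{U_b}$ and $T(b)=T_{U_b}$, and define
$$
X(\Gamma)=\sum_{i=1}^{2\ell}\sigma_if(r_i)+\Phi(b_0)-2\Phi(b_\ell)+\Phi(b_{2\ell}).
$$
Since $f(r_i)=y(b_i)-y(b_{i-1})+s(r_i,b_i)$, the sum telescopes, and
$$
|X(\Gamma)|\le T(b_0)+2T(b_\ell)+T(b_{2\ell})+\sum_{i=1}^{2\ell}s(r_i,b_i).
$$
Call $\Gamma$ \emph{typical} if the three values of $T$ are at most $H$ and the sum of slacks is at most one. For such a chain $|X(\Gamma)|\le4H+1$. By Lemma \ref{lem:potential}, (T2) and \eqref{eq:slack}, the expected number of atypical chains is at most
\begin{equation}\label{eq:atypical}
(p_m(H)+2\lambda\ell)V,\qquad\text{where }p_m(H)\to0\text{ as }H\to\infty .
\end{equation}

Set $h=4H+1+w$ and $\psi(x)=\max\{-h,\min\{x,h\}\}$. We shall derive incompatible lower and upper bounds for
$$
\Psi_\ell=\frac1\ell\,\E\sum_\Gamma\psi(X(\Gamma))\sum_{i=1}^{2\ell}\sigma_i\,\xi(r_i).
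$$

\medskip\noindent\emph{Step 3: The lower bound.}
Fix $i$ and regard the sum over chains as a sum over $r=r_i$. For good $r$ let $\Delta=\sigma_i(f_r(r)-f_r(\tilde r))$. Then \eqref{eq:exchange} gives
\begin{equation}\label{eq:parts}
\E\sum_\Gamma\psi(X)\,\sigma_i\,\xi(r_i)=\frac12\,\E\sum_\Gamma\I\{r_i\text{ good}\}\,\Delta\,\big(\psi(X)-\psi(\tilde X)\big).
\end{equation}
The move changes only the $i$-th term of the sum in $X$. Thus $X-\tilde X=\Delta+\Theta$, where $\Theta$ is the change in the three terms involving $\Phi$. The function $\psi$ is non-decreasing and $1$-Lipschitz, and $|\Delta|\le w$. It follows that
\begin{equation}\label{eq:pointwise}
\Delta\big(\psi(X)-\psi(\tilde X)\big)\ge\Delta^2\,\I\{\Gamma\text{ typical}\}-w\min\{|\Theta|,2h\}.
\end{equation}
The mean of $\Delta^2$ over $\tilde r$ is at least $v(r)\ge\tau$.

To bound $\Theta$, call $(\Gamma,i)$ \emph{exceptional} if, for one of the cubes $U$ containing $b_0$, $b_\ell$ or $b_{2\ell}$, the edge of $r_i$ in $A(\eta+\zeta_U)$ ends in $\zeta_U$ or has slack above one. For a given cube $U$ this happens to at most $m+s(N_U)\le T_U$ red points. By Lemma \ref{lem:potential} and (T2), the expected number of exceptional pairs is therefore at most
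$$
3\,\E\sum_{b\in B_Q}\min\{2\ell,T(b)\}\le\kappa_m(\ell)\,\ell V,
$$
where $\kappa_m(\ell)\to0$ as $\ell\to\infty$, uniformly in $\lambda$ and $L$. By \eqref{eq:exchange}, the same bound holds for the pairs that are exceptional after the move.

Suppose that $r=r_i$ is good and that $(\Gamma,i)$ is exceptional neither before nor after the move. Let $\omega$ be $\eta$, or $\eta+\zeta_U$ for one of the three cubes. If $\gamma>1$, the edges of the moving point in $A(\omega)$ and $A(\tilde\omega)$ have length at most $K$, because $\rho\le K$ throughout the cell. Using each of these two plans as a competitor for the other configuration, we get from \eqref{eq:lip} that $|F(\omega)-F(\tilde\omega)|$ is bounded by a constant depending on $K$. For $\gamma\le1$ this holds whatever the lengths are. Consequently
$$
|\Theta|\le C_K/m ,
$$
with $C_K$ independent of $m$.

We insert these estimates, \eqref{eq:good} and \eqref{eq:atypical} into \eqref{eq:parts} and \eqref{eq:pointwise}, and sum over the $2\ell$ values of $i$. For $\lambda\ell<\sqrt\tau$ and $L\to\infty$ this gives
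$$
\frac{\Psi_\ell}V\ge\tau\Big(\frac\delta2-p_m(H)-2\lambda\ell-o(1)\Big)-\frac{wC_K}m-2wh\,\kappa_m(\ell).
$$
Choose $m$ with $wC_K/m\le\tau\delta/16$, and then $H$ with $p_m(H)\le\delta/16$. This fixes $h$. Next choose $j_0$ such that $2wh\kappa_m(\ell)\le\tau\delta/16$ for all $\ell\ge2^{j_0}$. For any $J$, if $\lambda$ is small enough and then $L$ is large enough, we have
\begin{equation}\label{eq:lower}
\Psi_{2^j}\ge\tau\delta V/8,\qquad j_0\le j<j_0+J .
\end{equation}

\medskip\noindent\emph{Step 4: The upper bound.}
The map $r\mapsto A(A_\lambda(r))$ is injective where it is defined and takes a red value. Extend it to a permutation $P$ of $R_Q$ and put
$$
g_j=2^{-j}\sum_{i=0}^{2^j-1}\xi\circ P^i .
$$
For $\ell=2^j$ and any chain,
$$
\frac1\ell\sum_{i=1}^{2\ell}\sigma_i\,\xi(r_i)=(g_j-g_j\circ P^\ell)(r_1).
$$
Since $g_{j+1}=(g_j+g_j\circ P^\ell)/2$, the parallelogram law in $\ell^2(R_Q)$ shows that
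$$
\|g_j-g_j\circ P^{2^j}\|_2^2=4\big(\|g_j\|_2^2-\|g_{j+1}\|_2^2\big).
$$
The sum of these terms over all $j$ is at most $4\|\xi\|_2^2\le4w^2|R_Q|$. By $|\psi|\le h$ and the Cauchy--Schwarz inequality,
$$
\sum_{j=j_0}^{j_0+J-1}\Psi_{2^j}\le2hw\sqrt J\,V .
$$
For $J>(16hw/(\tau\delta))^2$ this contradicts \eqref{eq:lower}, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\delta(\lambda)=\limsup_LV^{-1}\E|\cD_\lambda|$, and let $M$ be a stationary matching with $\cC(M)\le\beta+\varepsilon$. Apply \eqref{eq:compare} to $N_M$ and use \eqref{eq:cross}, \eqref{eq:restrict} and \eqref{eq:limit}. This yields
\begin{equation}\label{eq:close}
\limsup_{L\to\infty}\frac1V\,\E|\{r\in R_Q:M(r)\ne A(r)\}|\le\delta(\lambda)+\frac\varepsilon\lambda .
\end{equation}
Hence two jointly stationary matchings of $(R,B)$, both of cost at most $\beta+\varepsilon$, disagree on a set of red points of intensity at most $2\delta(\lambda)+2\varepsilon/\lambda$.

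By \eqref{eq:limit} there is a stationary matching $M_*$ of cost $\beta$. Take two copies of it that are conditionally independent given $(R,B)$. They are jointly stationary. Taking $\varepsilon=0$ and letting $\lambda\downarrow0$, we see from Proposition \ref{prop:main} that they coincide almost surely. So $M_*$ is a function of $(R,B)$, and this function is equivariant by stationarity. The stability assertion follows by applying the same bound to $M$ and $M_*$, choosing first $\lambda$ and then $\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

Extend the samples to infinite sequences, and let $R\cap W_n$ and $B\cap W_n$ be initial segments of them with independent Poisson lengths of mean $n$. The samples then differ from $R\cap W_n$ and $B\cap W_n$ in $O(\sqrt n)$ points in expectation. It remains to show that requiring a perfect matching inside $W_n$ costs nothing to leading order.

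\begin{lemma}\label{lem:upper}
For $\theta=0$ and $\gamma\le1$ we have $\limsup_n\E F_n/n\le\beta$.
\end{lemma}

\begin{proof}
Let $L=n^{1/d}$ and $\mu=\sum_i(\delta_{Y_i}-\delta_{X_i})$. Since $\|x-x'\|^\gamma$ is a metric, Kantorovich--Rubinstein duality gives
\begin{equation}\label{eq:KR}
F_n=\sup\Big\{\int\varphi\,\dd\mu:\ \varphi(0)=0,\ |\varphi(x)-\varphi(x')|\le\|x-x'\|^\gamma\Big\}.
\end{equation}
Write $\mu=\mu_*+\nu+\nu'$. Here $\mu_*$ is the sum of $\delta_b-\delta_r$ over the edges of $M_*$ inside $W_n$, and $\nu=(B-R)|_{W_n}-\mu_*$. The contribution of $\mu_*$ to \eqref{eq:KR} has expectation at most $\beta n$. On $W_n$ we have $|\varphi|\le CL^\gamma$, so $\nu'$ contributes $O(L^\gamma\sqrt n)=o(n)$, because $\gamma<d/2$.

The expected total variation of $\nu$ is bounded by \eqref{eq:cross}. If $\gamma<1$, then
$$
L^\gamma\,\E\min\{1,\|Z_{M_*}\|/L\}\to0
$$
by dominated convergence, and $\nu$ contributes $o(n)$.

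Let $\gamma=1$. Then $\nu$ has expected total variation $O(n/L)$. The $1$-Lipschitz functions on $W$ that vanish at the origin can be approximated uniformly, to any precision, by finitely many smooth compactly supported functions. It thus suffices to show that $\E|\int\varphi\,\dd\nu|=o(n)$ for $\varphi=L\chi(\cdot/L)$, with one such function $\chi$ fixed. The integral of $\varphi$ against $(B-R)|_{W_n}$ is centred with standard deviation $O(L\sqrt n)=o(n)$. By dominated convergence, $\int\varphi\,\dd\mu_*$ differs by $o(n)$ in $L^1$ from
$$
\sum_{r\in R\cap W_n}\langle\nabla\chi(r/L),M_*(r)-r\rangle .
$$
Being a factor of a Poisson process, $M_*$ is ergodic. By uniqueness it commutes with $x\mapsto-x$, so $\E Z_{M_*}=0$. The mean ergodic theorem now shows that the last sum is $o(n)$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\varepsilon_n\to0$ and let $\pi_n'$ be any random permutation of cost at most $F_n+\varepsilon_nn$. Its edges between points of $R$ and $B$ form a partial matching to which Lemma \ref{lem:compact} applies. Taking $\pi_n'=\pi_n$ shows that $\liminf\E F_n/n\ge\beta$, so $\E F_n/n\to\beta$ by Lemma \ref{lem:upper}.

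In general, apply Lemma \ref{lem:compact} while also recording the marks of $M_*$. The law of $(R,B,M_*)$ is not affected by the shifts. So every subsequential limit has the form $(R,B,M_*,M)$ with $\cC(M)\le\beta$, and $M=M_*$ by Theorem \ref{thm:unique}. As the blue points are locally finite, two partners that converge to each other are equal with probability tending to one. Thus the expected number of edges of $\pi_n'$ that are not edges of $M_*$ is $o(n)$. This proves (a). Choosing $\pi_n'$ to maximise the number of disagreements with $\pi_n$ proves (b), since the sequence $(\varepsilon_n)$ was arbitrary.

For (c), the mean ergodic theorem gives the asserted limit for the edges of $M_*$ starting in $W_n$. By (a) and uniform integrability, those not shared with $\pi_n$ contribute $o(n)$. In particular, the shared edges have expected total cost $\beta n-o(n)$. The other edges of $\pi_n$ therefore have expected number and expected total cost $o(n)$, and they too contribute $o(n)$.
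\end{proof}

\section{Proof of Theorem \ref{thm:min}}\label{sec:min}

Suppose that with positive probability $M_*$ can be improved by a finite rematching. Then such rematchings of some bounded diameter occur with positive density. By \eqref{eq:close} with $\varepsilon=0$ and Proposition \ref{prop:main}, $A$ agrees with $M_*$ at all but $o(V)$ points in expectation. For large $L$, one of these rematchings would then improve $A$ with positive probability, which is impossible. A finite rematching preserves the sum of the edge vectors, so the linear term in $c$ plays no role here. Hence $M_*$ is minimal.

\begin{proof}[Proof of (a)]
Let $M$ be stationary and minimal with finite cost. Its edges inside $Q$ form an optimal assignment of their endpoints. By the duality \eqref{eq:KR}, their total cost exceeds that of the edges of $M_*$ inside $Q$ by at most $CL^\gamma$ times the number of edges of $M$ or $M_*$ with exactly one endpoint in $Q$. By \eqref{eq:cross} and $\gamma<1$, this error has expectation $o(V)$. So $\cC(M)\le\beta$, and $M=M_*$.
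\end{proof}

\begin{proof}[Proof of (b)]
Each $M_\theta$ is minimal and ergodic, with finite mean length. Conversely, let $M$ have these properties. Apply duality to finite sets of edges and use the Arzel\`a--Ascoli theorem. This gives a $1$-Lipschitz function $\varphi$ on $\R^d$ with $\varphi(0)=0$ and
\begin{equation}\label{eq:calib}
\varphi(b)-\varphi(r)=\|b-r\|\qquad\text{for all edges $(r,b)$ of }M .
\end{equation}
These functions form a compact convex set, from which we select measurably. Shift $(R,B,M,\varphi)$ by a uniform point of a growing cube, renormalise $\varphi$ at the origin, pass to a subsequential limit in law, and take the conditional expectation given $(R,B,M)$. All these operations preserve \eqref{eq:calib} and the Lipschitz bound. We may therefore assume that $\nabla\varphi$ is a stationary function of $(R,B,M)$, and hence ergodic.

Let $\theta$ be its mean. If $\|\theta\|=1$, then $\nabla\varphi=\theta$ almost everywhere, and by \eqref{eq:calib} all edges are parallel to $\theta$. This has probability zero, so $\|\theta\|<1$. Put $\bar\varphi=\varphi-\langle\theta,\cdot\rangle$. The ergodic theorem and the Lipschitz bound give $\sup_Q|\bar\varphi|=o(L)$ almost surely. For the cost $c$ with this $\theta$ we have $c(x,x')\ge\bar\varphi(x')-\bar\varphi(x)$, with equality on the edges of $M$. Summing over the edges inside $Q$, we find that the cost of $M$ there exceeds that of $M_\theta$ by at most $\sup_Q|\bar\varphi|$ times the number of edges of the two matchings with exactly one endpoint in $Q$. By \eqref{eq:cross} this is $o(V)$ in probability. The ergodic theorem yields $\cC(M)\le\cC(M_\theta)$, and so $M=M_\theta$ by Theorem \ref{thm:unique}.

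It remains to show that the family is uncountable. Fix a unit vector $e$ and $t>1$. Apply the factor $M_0$ to $(R,B-te)$ and shift the blue endpoints back. The resulting stationary matching has typical edge $te+Z_{M_0}$. For $\theta=(1-t^{-2})e$ its cost is
$$
\E\|te+Z_{M_0}\|-t+1/t ,
$$
which tends to zero as $t\to\infty$, because $\E Z_{M_0}=0$. On the other hand, every stationary matching with $\E Z_M=0$ has cost $\E\|Z_M\|\ge\E\|Z_{M_0}\|>0$. Hence $\E Z_{M_\theta}\ne0$ for large $t$. By uniqueness, rotating $\theta$ rotates this vector, which produces uncountably many distinct matchings.
\end{proof}

\end{document}
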